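\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}
\title[Displaceable monotone Lagrangian tori]
{Displaceable monotone Lagrangian tori and symplectic Fano manifolds which are not uniruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

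\begin{abstract}
We show that a closed symplectic manifold with $c_1=[\omega]$ need not be uniruled. We give examples of dimension $14$, whose finite covers have arbitrarily large Gromov width. We also construct, in each even dimension at least $24$, infinitely many simply connected closed symplectic manifolds with $c_1=[\omega]$ which are not K\"ahler.

Both constructions give monotone Lagrangian tori which are displaceable. Hence Cho's theorem on monotone toric fibers does not extend to monotone tori in closed monotone symplectic manifolds, even simply connected ones.
\end{abstract}

\maketitle

\section{Introduction}
This paper answers two questions which arise when one tries to carry a theorem of Cho beyond toric geometry. In \cite{C}, Cho proved that the monotone Lagrangian torus fiber of every toric Fano manifold is non-displaceable, by twisting Floer cohomology with non-unitary line bundles and complex valued two forms. Entov and Polterovich \cite{EP} obtained the same non-displaceability from quasi-states. The first question is whether this is a property of all monotone Lagrangian tori in closed symplectic manifolds with $c_1=[\omega]$. Such manifolds are called monotone, or symplectic Fano. The second question lies behind the first. It asks whether monotone manifolds share the basic properties of Fano manifolds, beginning with the existence of a non-zero count of rational curves through a point.

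Both answers are negative. Our first result (Theorem \ref{thm:unir}) is that \emph{there are closed monotone symplectic manifolds which are not uniruled}, that is, all of their genus zero Gromov--Witten invariants with a point constraint vanish in non-zero homology classes. We find them in dimension $14$ and in every even dimension at least $300$. Our second result (Theorem \ref{thm:sc}) is that \emph{in every even dimension at least $24$ there are infinitely many simply connected closed monotone symplectic manifolds which are not K\"ahler}. In both families we find \emph{displaceable monotone Lagrangian tori}, with any prescribed number of pairwise disjoint Hamiltonian isotopic copies.

Recall that a Fano manifold is covered by rational curves, by the work of Mori \cite{Mo}. Koll\'ar \cite{K} and Ruan \cite{Ru} deduced that it has a non-zero Gromov--Witten invariant with a point constraint. Fano manifolds are also simply connected, and in each dimension they form finitely many deformation families \cite{KMM}. In real dimension four nothing is lost in passing to the symplectic category, since every closed monotone four-manifold is a del Pezzo surface (see \cite{OO}). Non-K\"ahler monotone manifolds appear from dimension $12$ on, as twistor spaces of hyperbolic manifolds (Reznikov \cite{Re}, Fine and Panov \cite{FP}), and more generally as compact quotients of coadjoint orbits (Della Vedova and Gatti \cite{DG}). All of these have infinite fundamental group. As far as we know, it has remained open whether every closed monotone manifold is uniruled, and whether every simply connected one is a Fano manifold.

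On the Lagrangian side, displaceable monotone tori are easy to find if monotonicity is required only on $\pi_2$. A small circle in a two-torus is an example. In closed simply connected manifolds, displaceable monotone Lagrangian submanifolds were first found by Oakley and Usher \cite{OU}. For tori the known results point toward rigidity. For instance, Faisal \cite{F} showed that every integral, spin, aspherical closed Lagrangian submanifold of a monotone toric manifold meets the monotone fiber. We know of no earlier displaceable monotone torus in a closed manifold with $c_1=[\omega]$.

To explain the first construction, recall that a non-zero count of spheres through a point bounds the size of a Darboux ball \cite{G}, and note that such a count passes to finite covers. We consider a coadjoint orbit of $Sp(2,1)$ with compact stabilizer, which is monotone. When it is scaled down, it approaches a nilpotent orbit \emph{of the same dimension}. A Darboux chart of the nilpotent orbit survives in the nearby orbits, and scaling back produces arbitrarily large balls. Hence the compact quotients cannot be uniruled.

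For the second construction, we divide the product of two twistor spaces of hyperbolic six-space by a lattice generated by point reflections, and resolve the singularities. The idea of killing the fundamental group by resolving an orbifold quotient is due to Fine and Panov \cite{FP}, who used it for symplectic Calabi--Yau six-manifolds. In the monotone case the blow-ups have a prescribed positive size, so we need the singular points to be far apart. In higher rank, the normal subgroup theorem of Margulis shows that point reflections generate a lattice however far apart they are.

We remark that the orbits we use belong to the class studied in \cite{DG}, and we claim no novelty for their monotonicity. The degeneration of elliptic orbits to nilpotent ones is classical in representation theory. We do not obtain an example which is both simply connected and not uniruled. This is discussed in the last section.

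\section{Monotone coadjoint orbits}
\subsection{Monotone and uniruled manifolds}
A connected symplectic manifold $(M,\omega)$ is called \emph{monotone} if $c_1(M)=[\omega]$ in $H^2(M;\RR)$. A closed Lagrangian submanifold $L\subset M$ is called \emph{monotone} if its Maslov class satisfies $\mu=2\omega$ on $H_2(M,L)$. The ball $\{\pi|z|^2\le a\}\subset\CC^n$ has capacity $a$. The \emph{Gromov width} of $M$ is the supremum of the capacities of the symplectically embedded balls of full dimension.

\begin{lemma}\label{lem:gen}
Let $L$ be a closed Lagrangian submanifold of a monotone manifold $M$. Suppose that $\mu=2\omega$ holds on a family of classes in $H_2(M,L)$ whose boundaries generate $H_1(L)$. Then $L$ is monotone. In particular, this holds if $L$ is monotone in a simply connected open subset of $M$.
\end{lemma}
\begin{proof}
Every class in $H_2(M,L)$ differs from an integral combination of the given ones by a class coming from $H_2(M)$. On such a class we have $\mu=2c_1=2\omega$.
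\end{proof}

The following definition is standard (see \cite{HLR}, \cite{Mc}). For monotone manifolds, the invariants in it are defined by counting simple spheres for a generic almost complex structure \cite[Section 7.1]{MS}.

\begin{definition}
A closed symplectic manifold $M$ is called \emph{uniruled} if there are a non-zero class $\beta\in H_2(M;\ZZ)$ and classes $a_2,\dots,a_l\in H^*(M;\QQ)$ such that the genus zero invariant $GW^M_{\beta}(pt,a_2,\dots,a_l)$ is not zero.
\end{definition}

\subsection{The orbits}
Let $(\KK,p,q)$ be either $(\RR,6,1)$ or $(\HH,2q,q)$ with $q\ge1$, where $\HH$ denotes the quaternions. Let $G$ be the identity component of the isometry group of the form $|x|^2-|y|^2$ on $\KK^p\oplus\KK^q$. Thus
$$G=SO_0(6,1),\ K=SO(6)\qquad\text{or}\qquad G=Sp(2q,q),\ K=Sp(2q)\times Sp(q),$$
where $K$ is the maximal compact subgroup which preserves the two summands. Let $X=G/K$ be the symmetric space, with base point $o$. In the Cartan decomposition $\fg=\fk\oplus\fp$ we have $\fp\cong \mathrm{Hom}_\KK(\KK^q,\KK^p)$. We identify $\fg$ with its dual by the invariant form $\langle A,B\rangle=-\frac12\mathrm{Re}\,\mathrm{tr}(AB)$, which is positive on $\fk$ and negative on $\fp$.

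Let $\xi_0\in\fk$ be the real matrix which is zero on $\KK^q$, and is block diagonal with blocks $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ on $\KK^p$. Its stabilizer $H$ preserves its kernel and its image, and so lies in $K$. We have $H=U(3)$ in the real case and $H=U(2q)\times Sp(q)$ in the quaternionic case. In both cases
\begin{equation}\label{eq:center}
\fh=\RR\xi_0\oplus[\fh,\fh],
\end{equation}
and $\RR\xi_0$ is the center of $\fh$. We consider the orbit
$$Z=\Ad(G)\xi_0=G/H$$
with its Kirillov--Kostant--Souriau form $\omega_0$. This is the invariant form given at $\xi_0$ by $\omega_0(A,B)=\langle\xi_0,[A,B]\rangle$ for $A,B\in\fg/\fh$. The action of $G$ on $Z$ is Hamiltonian.

There is a projection $\pi:Z\to X$ with compact fiber $F=K/H$. This fiber is $\CP^3$ in the real case, and the Lagrangian Grassmannian $Sp(2q)/U(2q)$ in the quaternionic case. In particular $Z$ is simply connected. Put $2m=\dim_\RR F$ and $2k=\dim_\RR\fp$. Then
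\begin{equation}\label{eq:mk}
(m,k)=(3,3)\qquad\text{or}\qquad (m,k)=(2q^2+q,\ 4q^2).
\end{equation}

\begin{prop}\label{prop:mono}
There is a positive multiple $\omega$ of $\omega_0$ with the following property. The orbit $Z$ has a $G$-invariant compatible almost complex structure, and $\det TZ$ has a $G$-invariant unitary connection whose first Chern form equals $\omega$.
\end{prop}
\begin{proof}
Write $\fk=\fh\oplus\fm$ as an orthogonal sum, so that $T_{\xi_0}Z=\fm\oplus\fp$. The elements of $\fm$ are the skew-Hermitian endomorphisms of $\KK^p$ which anticommute with $\xi_0$. Hence $(\ad\,\xi_0)^2$ equals $-4$ on $\fm$, and it equals $-1$ on $\fp$. Define
$$I=\tfrac12\,\ad\,\xi_0\ \text{ on }\fm,\qquad I=-\ad\,\xi_0\ \text{ on }\fp.$$
We have $\omega_0(A,B)=\langle[\xi_0,A],B\rangle$, and the form $\langle\,,\rangle$ is positive on $\fm$ and negative on $\fp$. So $I$ is compatible with $\omega_0$. It commutes with $H$, and therefore extends to an invariant almost complex structure.

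The line bundle $\det TZ$ is associated to a character of $H$. The splitting $\fg=\fh\oplus(\fm\oplus\fp)$ gives it an invariant unitary connection, whose Chern form is a closed invariant two form. Every such form is a multiple of $\omega_0$. Indeed, by Whitehead's lemma it is given by $(A,B)\mapsto\langle\zeta,[A,B]\rangle$ for some $\zeta\in\fg$. Since $\fh$ lies in its kernel, $\zeta$ commutes with $\fh$. In particular $\zeta$ commutes with $\xi_0$, so it belongs to the center $\RR\xi_0$ of $\fh$.

It remains to find the sign of the multiple, and for this we restrict to $F$. The circle $\exp(t\xi_0)$ acts with weight $2$ on $(\fm,I)$ and with weight $-1$ on $(\fp,I)$. So it acts with weight $2m-k$ on $\det T_{\xi_0}Z$ and with weight $2m$ on $\det T_{\xi_0}F$. By \eqref{eq:center}, the differential of a character of $H$ is determined by this weight. Hence
$$c_1(Z)|_F=\frac{2m-k}{2m}\,c_1(F).$$
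The fiber $F$ is an irreducible compact Hermitian symmetric space with invariant K\"ahler form $\omega_0|_F$, so $c_1(F)$ is a positive multiple of $[\omega_0|_F]$. By \eqref{eq:mk}, the number $2m-k$ equals $3$ or $2q$, and is positive.
\end{proof}

From now on $Z$ carries the form $\omega$. Proposition \ref{prop:mono} is an identity between invariant forms, and it passes to products. So if a discrete subgroup of a product of our groups acts freely on an invariant connected open subset of the product of the orbits, then the quotient is monotone.

We will also use the following elementary fact.

\begin{lemma}\label{lem:inj}
Let a group $\Lambda$ act properly discontinuously and cocompactly by isometries on a Riemannian manifold. For every $R>0$ there is a finite set $S\subset\Lambda\setminus\{1\}$ with the following property. If a normal subgroup of $\Lambda$ is disjoint from $S$, then each of its non-trivial elements moves every point by more than $R$.
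\end{lemma}
\begin{proof}
Choose a compact set whose translates cover the manifold. Let $S$ consist of the non-trivial elements which move some point of this set by at most $R$. A non-trivial element which moves any point by at most $R$ is conjugate to an element of $S$.
\end{proof}

\section{Monotone manifolds which are not uniruled}
In this section we use the quaternionic orbits. We write $Z_q$ for the orbit of $Sp(2q,q)$. By \eqref{eq:mk} its real dimension is $2(6q^2+q)$. Thus
$$Z_1=Sp(2,1)/(U(2)\times Sp(1))$$
has dimension $14$, and $Z_2$ has dimension $52$.

\begin{theorem}\label{thm:unir}
Let $n=7$ or $n\ge150$. There is a closed monotone symplectic manifold $M$ of dimension $2n$ with the following properties.
\begin{enumerate}
\item The finite covers of $M$ have unbounded Gromov width.
\item $M$ is not uniruled.
\item For every $j$, some finite cover of $M$ contains $j$ pairwise disjoint, Hamiltonian isotopic, monotone Lagrangian tori.
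\end{enumerate}
For $n=7$, one can take $M=\Gamma\backslash Z_1$ for any torsion free cocompact lattice $\Gamma\subset Sp(2,1)$.
\end{theorem}

\begin{remark}
For the invariant almost complex structure, the fibers of $\pi$ are complex submanifolds covered by rational curves. So for this particular structure there is a holomorphic sphere through every point of $M$. The theorem says that all counts of these spheres through a point vanish.
\end{remark}

The proof uses two statements, which we prove in the next two subsections.

\begin{prop}\label{prop:width}
The orbit $Z_q$ has infinite Gromov width.
\end{prop}

\begin{lemma}\label{lem:cover}
Let $M$ be a closed monotone symplectic manifold, and suppose that $GW^M_\beta(pt,a_2,\dots,a_l)\neq0$ with $\beta\neq 0$. Then every connected finite cover of $M$ has Gromov width at most $\omega(\beta)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:unir}]
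Each $n$ in the statement can be written as $7a+26b$ with integers $a,b\ge0$. Put $Z=Z_1^a\times Z_2^b$, and let $G$ and $X$ be the corresponding products. By a theorem of Borel \cite{B}, the group $G$ has a torsion free cocompact lattice $\Gamma$. It acts freely on $X$, and hence on $Z$. The quotient $M=\Gamma\backslash Z$ is closed since the fibers of $\pi$ are compact, and it is monotone by Proposition \ref{prop:mono}.

A product of balls contains a ball of the smallest of their capacities. So by Proposition \ref{prop:width}, $Z$ contains a ball of any prescribed capacity. This ball is compact, and its image in $X$ has some finite diameter $R$. The group $\Gamma$ is finitely generated and linear, hence residually finite. By Lemma \ref{lem:inj}, it has a normal subgroup $\Gamma'$ of finite index whose non-trivial elements move every point of $X$ by more than $R$. Then the ball embeds in $\Gamma'\backslash Z$. This proves (1), and (2) follows from Lemma \ref{lem:cover}.

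For (3), take the product of $n$ circles of area $1$ in $\CC^n$, and $j$ pairwise disjoint translates of it. After cutting off the Hamiltonians of the translations, these tori are Hamiltonian isotopic by isotopies compactly supported in the interior of one ball. By (1) this ball embeds in a finite cover of $M$. The tori are monotone there by Lemma \ref{lem:gen}.
\end{proof}

\subsection{Large balls from a nilpotent orbit}
We prove Proposition \ref{prop:width}. Since a constant factor does not matter, we work with the Kirillov--Kostant--Souriau forms.

Write $\RR^{2q}\oplus\RR^q=(\RR^{2,1})^q$. The diagonal action gives an embedding $SO_0(2,1)\subset Sp(2q,q)$, under which $\xi_0$ is the generator of the rotations of the positive plane of $\RR^{2,1}$. Let $e_1,e_2$ be the basis of this plane, and let $e_0$ be the timelike basis vector. Let $g_r$ be the boost in the plane of $e_0$ and $e_1$. Then
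\begin{equation}\label{eq:boost}
\Ad(g_r)\xi_0=(\cosh r)\,\xi_0+(\sinh r)\,b,
\end{equation}
where $b$ generates the boosts in the plane of $e_0$ and $e_2$. For $0\le s\le1$, put
$$\xi_s=\xi_0+s\,b .$$
Taking $s=\tanh r$ in \eqref{eq:boost}, we see that for $s<1$ the orbit of $\xi_s$ is $\sqrt{1-s^2}\cdot Z_q$. It is therefore symplectomorphic to $(Z_q,\sqrt{1-s^2}\,\omega_0)$. The limit $\xi_1$ is a non-zero nilpotent element of $\mathfrak{so}(2,1)$.

We claim that the orbit of $\xi_1$ has the same dimension as $Z_q$. The Lie algebra $\fg$ is a representation of $SO_0(2,1)$, and not only of its double cover. So it is a direct sum of irreducible representations of odd dimension. On each of them, the rotation generator and a non-zero nilpotent element both have a one dimensional kernel. Hence the centralizers of $\xi_0$ and $\xi_1$ in $\fg$ have the same dimension, which proves the claim. (For $q=1$, the summands have dimensions $3,5,5,5,1,1,1$, and both centralizers have dimension $7$.)

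Choose a linear complement $\mathfrak q\subset\fg$ to the centralizer of $\xi_1$, and define
$$\psi_s:\mathfrak q\to\fg,\qquad \psi_s(A)=\Ad(\exp A)\,\xi_s .$$
The map $\psi_1$ is an immersion at $0$, so it is an embedding on some closed ball $W\subset\mathfrak q$ around $0$. Then $\psi_s|_W$ is an embedding for all $s$ close to $1$. By the claim, it is an embedding of codimension zero into the orbit of $\xi_s$.

Let $\Omega_s$ be the pull-back to $W$ of the symplectic form of this orbit. It is also the pull-back under $\exp:W\to G$ of the left invariant form $(A,B)\mapsto\langle\xi_s,[A,B]\rangle$. Hence $\Omega_s$ depends smoothly on $s$, up to and including $s=1$, and $\Omega_1$ is symplectic. By Darboux's theorem, the interior of $(W,\Omega_1)$ contains a ball of some capacity $\delta>0$. The forms $\Omega_s-\Omega_1$ have primitives on $W$ which tend to zero smoothly. So by Moser's argument, $(W,\Omega_s)$ contains a ball of the same capacity $\delta$ for all $s$ close to $1$.

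It follows that $(Z_q,\omega_0)$ contains a ball of capacity $\delta/\sqrt{1-s^2}$ for all $s<1$ close to $1$. This proves the proposition. \qed

\subsection{Invariants of finite covers}
We prove Lemma \ref{lem:cover}. By multilinearity and Thom's theorem, we may assume that each $a_i$ is Poincar\'e dual to a smooth map $f_i:Y_i\to M$ from a closed oriented manifold. Choose a compatible almost complex structure $J$, a point $x$ and the maps $f_i$ generically. Consider the $J$-holomorphic stable maps $u$ of genus zero and class $\beta$ with marked points $z_1,\dots,z_l$, together with points $y_i\in Y_i$, such that
$$u(z_1)=x,\qquad u(z_i)=f_i(y_i)\quad(i\ge2).$$
Since $M$ is monotone, the evaluation image of the nodal and the multiply covered maps has codimension at least two. So there are finitely many solutions, each of them is a simple sphere which is cut out transversally, and their signed count is the given invariant \cite[Sections 6.6 and 7.1]{MS}.

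Let $\varpi:M'\to M$ be a connected finite cover. Pull back $J$ and the maps $f_i$ to $M'$, and choose a point $x'$ over $x$. A nodal curve of genus zero is simply connected, so each stable map above has exactly one lift with $z_1$ mapped to $x'$. These lifts are all the solutions of the lifted problem in classes $\beta'$ with $\varpi_*\beta'=\beta$. They are simple spheres with the same linearized problems as their projections, so they are transversal and have the same signs. By Gromov compactness and the implicit function theorem, the count is unchanged if we perturb the data on $M'$ slightly to generic data. Hence
$$\sum_{\varpi_*\beta'=\beta}GW^{M'}_{\beta'}(pt,\varpi^*a_2,\dots,\varpi^*a_l)=GW^M_\beta(pt,a_2,\dots,a_l)\ne0 .$$
So $M'$ has a non-zero invariant with a point constraint, in a class of area $\omega(\beta)$.

The rest is Gromov's argument \cite{G}. Given a ball in $M'$, choose a compatible almost complex structure which is standard on it. Since the invariant is not zero, there is a non-constant holomorphic sphere of area at most $\omega(\beta)$ through the center. This sphere must leave the ball. By the monotonicity formula, its area is at least the capacity of the ball. \qed

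\section{Simply connected examples}
In this section $G=SO_0(6,1)$. So $X$ is hyperbolic six-space, and $Z=SO_0(6,1)/U(3)$ is its twistor space, of dimension $12$.

\begin{theorem}\label{thm:sc}
For every $n\ge12$ there is a sequence $M_1,M_2,\dots$ of closed, simply connected, monotone symplectic manifolds of dimension $2n$ with the following properties.
\begin{enumerate}
\item The Euler characteristic of $M_j$ tends to infinity.
\item For large $j$, the manifold $M_j$ is not homotopy equivalent to a Fano manifold. In particular, its symplectic form is not K\"ahler for any complex structure.
\item $M_j$ contains $j$ pairwise disjoint, Hamiltonian isotopic, monotone Lagrangian tori.
\end{enumerate}
\end{theorem}

We first construct a circle action on $Z$, which gives both the torus and the blow-ups. Then we construct the lattices, and we prove the theorem in the last subsection.

\subsection{A circle action}
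By the Cartan decomposition of $G$, each point of $Z$ is uniquely of the form $\xi=\Ad(\exp v)J$ with $v\in\fp=\RR^6$ and $J\in F=\Ad(K)\xi_0$. Here $J$ is an orthogonal complex structure on $\RR^6$, and $|v|$ is the distance from $o$ to $\pi(\xi)$. We use $(v,J)$ as coordinates on $Z$. The group $K$ acts by $g(v,J)=(gv,gJg^{-1})$, and it is transitive on each level set of $|v|$. By the computation \eqref{eq:boost} in the span of $e_0$, $v$ and $Jv$, the $\fk$-component of $\xi$ is
\begin{equation}\label{eq:kpart}
\xi_\fk=J+(\cosh|v|-1)\,\eta ,
\end{equation}
where $\eta$ equals $J$ on the plane spanned by $v$ and $Jv$, and is zero on its orthogonal complement.

\begin{lemma}\label{lem:circle}
A positive multiple $h$ of $\cosh|v|-1$ generates an action of $\RR/\ZZ$ on $Z$, given up to the direction of time by
$$\rho_t(v,J)=(e^{2\pi tJ}v,\,J).$$
\end{lemma}
\begin{proof}
Fix $\xi=(v,J)$, and let $f$ be the linear function $\langle\,\cdot\,,J\rangle$ on $Z$. Up to a constant factor which does not depend on $J$, the Hamiltonian flow of $f$ is the action of $\exp(tJ)$. This action sends $(v,J)$ to $(e^{tJ}v,J)$. So it suffices to show that $f$ and $\cosh|v|$ have the same differential at $\xi$.

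If $v=0$, both differentials vanish. Otherwise $T_\xi Z$ is spanned by the ray $s\mapsto(sv,J)$ and the $K$-orbit of $\xi$. Along the ray we have $f=2+\cosh(s|v|)$ by \eqref{eq:kpart}. Along the orbit $\cosh|v|$ is constant, and for $\zeta\in\fk$ we have
$$df([\zeta,\xi])=\langle\zeta,[\xi,J]\rangle=\langle\zeta,[\xi_\fk,J]\rangle=0,$$
because $\eta$ commutes with $J$.
\end{proof}

The function $h$ is proper and $K$-invariant. The action fixes $F=h^{-1}(0)$ and is free elsewhere. The map $\rho_{1/2}(v,J)=(-v,J)$ is the action of the point reflection of $X$ at $o$.

We recall the standard description of such actions (\cite{GS}, \cite{L}). Our normalization is that $\pi|z|^2$ generates the action $z\mapsto e^{2\pi it}z$ on $\CC$. Let a proper function $h:N\to[0,\infty)$ generate an action of $\RR/\ZZ$ which fixes the connected set $N_0=h^{-1}(0)$ and is free elsewhere. Let $\nu$ be the normal bundle of $N_0$, of complex rank $d$. All weights on $\nu$ are equal to $1$. For $c>0$, the reduced space $(N_c,\omega_c)$ at the level $c$ is the bundle $\mathrm{pr}:P(\nu)\to N_0$ of lines in $\nu$. If $u=c_1(\mathcal O(1))$, then
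\begin{equation}\label{eq:red}
[\omega_c]=\mathrm{pr}^*[\omega|_{N_0}]+c\,u,\qquad c_1(N_c)=\mathrm{pr}^*\big(c_1(N)|_{N_0}\big)+d\,u .
\end{equation}
Moreover, in the symplectic cut of $\{h\ge c\}$, the divisor $N_c$ has normal bundle $\mathcal O(-1)$. For small $c$ these facts follow from the local normal form. For all $c$ they follow from the Duistermaat--Heckman theorem and deformation invariance.

\subsection{A monotone torus}
\begin{prop}\label{prop:torus}
The twistor space $Z$ contains a monotone Lagrangian torus.
\end{prop}
\begin{proof}
Let $Q$ be the reduced space of $Z$ at the level $h=3$. Since $d=3$ and $Z$ is monotone, \eqref{eq:red} shows that $Q$ is monotone. The group $K$ acts transitively on $Q$ with stabilizer $U(1)\times U(2)$. By \eqref{eq:kpart}, the moment map $\xi\mapsto\xi_\fk$ identifies $Q$, up to scale, with the coadjoint orbit of $SO(6)$ with rotation numbers $(\lambda,1,1)$ for some $\lambda>1$. Under $Spin(6)\cong SU(4)$ this is, up to sign, the space of Hermitian $4\times4$ matrices with eigenvalues
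$$\tfrac12(\lambda+2),\quad \tfrac12(\lambda-2),\quad -\tfrac12\lambda,\quad -\tfrac12\lambda .$$

We use the following result (\cite{CK}, see also \cite{NNU}). On a monotone coadjoint orbit of a unitary group, the fiber of the Gelfand--Cetlin system over the center of the polytope, which is an interior point, is a monotone Lagrangian torus. Let $L_0\subset Q$ be this torus, and let $L\subset h^{-1}(3)$ be its preimage. Then $L$ is Lagrangian, and it is a circle bundle over $L_0$.

This bundle is trivial. Indeed, $H^2(Q;\ZZ)$ is generated by the Chern classes of the eigenline bundles of the two simple eigenvalues. Over the interior of the polytope, neither of these is an eigenvalue of the upper left $3\times3$ block. So the corresponding eigenvectors have non-zero last coordinate, and both line bundles are trivial on $L_0$. Hence $L$ is a torus.

To see that $L$ is monotone, we apply Lemma \ref{lem:gen}. As $Q$ is simply connected, each loop in $L_0$ bounds a disc in $Q$. Lift this disc to $h^{-1}(3)$. The lift has boundary on $L$ and has the same area. It also has the same Maslov index, since along it the pair $(TZ,TL)$ is the sum of the pull-back of $(TQ,TL_0)$ and a trivial pair $(\CC,\RR)$ spanned by the generator of the action. So $\mu=2\omega$ on these discs.

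The remaining generator of $H_1(L)$ is an orbit. It bounds the disc swept out by the action from a path which joins $F$ to $L$, and this disc has area $3$. Choose a symplectic frame along the path and transport it by the action. In this frame $TL$ is constant along the boundary, while at the center the frame turns with three weights equal to $1$. So the Maslov index is $6$, and again $\mu=2\omega$.
\end{proof}

\subsection{Lattices generated by point reflections}
For $x\in X\times X$, let $\sigma_x\in G\times G$ be the point reflection at $x$. Its only fixed point is $x$. We also write $o$ for the base point $(o,o)$.

\begin{lemma}\label{lem:lattice}
For every $R>0$ there is a cocompact lattice $\Gamma\subset G\times G$ with the following properties.
\begin{enumerate}
\item $\Gamma$ contains $\sigma_o$, and is generated by the point reflections which it contains.
\item Every non-trivial element of $\Gamma$ with a fixed point in $X\times X$ is a point reflection.
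\item $\Gamma$ has a subgroup $\Gamma_0$ of index two whose non-trivial elements move every point of $X\times X$ by more than $R$.
\item If $\sigma_x,\sigma_y\in\Gamma$ and $x\ne y$, then the distance from $x$ to $y$ exceeds $R/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\alpha=-2\cos(2\pi/7)$, and let $\mathfrak o$ be the ring of integers of the totally real cubic field $\QQ(\alpha)$. Two of the conjugates of $\alpha$ are positive and one is negative. So the quadratic form
$$x_1^2+\dots+x_6^2-\alpha\, x_0^2$$
has signature $(6,1)$ at two real places and is definite at the third. Let $\Lambda$ be the group of those matrices over $\mathfrak o$ which preserve this form and lie in $SO_0(6,1)$ at the first two places. By restriction of scalars and the theorem of Borel and Harish-Chandra, $\Lambda$ is an irreducible cocompact lattice in $G\times G$ (see \cite[Section 5.5]{WM}). It contains the matrix $\sigma_o$ which changes the signs of $x_1,\dots,x_6$.

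Let $\Lambda(\ell)$ be the normal subgroup of matrices congruent to the identity modulo an integer $\ell\ge13$. It is torsion free by Minkowski's lemma. By Lemma \ref{lem:inj}, we can choose $\ell$ so large that its non-trivial elements move every point by more than $R$. Put
$$\widehat\Gamma=\Lambda(\ell)\cup\sigma_o\Lambda(\ell).$$

Suppose that $\tau\in\widehat\Gamma\setminus\{1\}$ has a fixed point. Then $\tau$ has finite order, so $\tau\in\sigma_o\Lambda(\ell)$. Its square has finite order and lies in $\Lambda(\ell)$, so $\tau^2=1$. The trace of $\tau$ is then an integer between $-7$ and $7$ which is congruent to $-5$ modulo $\ell$. Hence it equals $-5$, and the $+1$ eigenspace of $\tau$ is a line. At each of the two places, $\tau$ fixes a point of hyperbolic space, so this line is timelike. Thus $\tau$ is a point reflection.

Let $\Gamma$ be the subgroup generated by all the point reflections in $\widehat\Gamma$. It is a non-trivial normal subgroup of $\widehat\Gamma$. The normal subgroup theorem of Margulis \cite[Chapter IV]{Ma} states the following. Let a connected semisimple Lie group have finite center, no compact factors and real rank at least two. Then a normal subgroup of an irreducible lattice in it is central or has finite index. The group $G\times G$ has rank two and trivial center. So $\Gamma$ has finite index in $\widehat\Gamma$, and it is a cocompact lattice.

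Now (1) and (2) are clear, and (3) holds with $\Gamma_0=\Gamma\cap\Lambda(\ell)$. For (4), the element $\sigma_x\sigma_y$ belongs to $\Gamma_0$, and it moves $y$ by twice the distance from $x$ to $y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sc}}
It suffices to prove (1) and (3) for $n=12$. For larger $n$, we multiply by the monotone $\CP^{n-12}$ and its Clifford torus. Statement (2) follows from (1), because Fano manifolds of a given dimension form finitely many deformation families \cite{KMM}, and a monotone K\"ahler manifold is Fano.

Put $N=Z\times Z$, and write $\pi:N\to X\times X$ for the projection. Let $h_o$ be the sum of the functions $h$ on the two factors. It generates the diagonal circle action, which fixes $\pi^{-1}(o)=F\times F$ and is free elsewhere. The normal bundle of the fixed set has rank $d=6$, and the time $1/2$ map of the action is $\sigma_o$. Since $h_o$ is invariant under $K\times K$, it has a well defined translate $h_x$ for each $x\in X\times X$. Choose $r_0$ such that $\{h_o\le5\}$ lies over the ball $B(o,r_0)$.

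Fix $j$. The product of two copies of the torus of Proposition \ref{prop:torus} is a monotone torus in $N$, by Lemma \ref{lem:gen}. It is compact, so it has $j$ pairwise disjoint translates under $G\times G$. This group is connected and its action is Hamiltonian. After cutting off, the translates are Hamiltonian isotopic by isotopies compactly supported in $\pi^{-1}(B(o,r_1))$ for some $r_1$. We take $\Gamma$ from Lemma \ref{lem:lattice}, with
$$R>\max\{\,j,\ 4(2r_1+r_0+1)\,\}.$$

\smallskip
\noindent\emph{The manifold.} Call $x$ a \emph{center} if $\sigma_x\in\Gamma$. The balls $B(x,R/4)$ around the centers are pairwise disjoint, and the stabilizer of a center $x$ is $\{1,\sigma_x\}$. Away from the fibers over the centers, $\Gamma$ acts freely on $N$. So $\Gamma\backslash N$ is a closed orbifold, which near each singular fiber is identified with $\{h_x<5\}/\sigma_x$. On the smooth part of this neighborhood the circle $\RR/\frac12\ZZ$ acts freely.

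At each singular fiber we make the symplectic cut \cite{L} which keeps $\{h_x\ge4\}$. The result is a closed symplectic manifold $M=M_j$. It contains a divisor $E_x$ for each $\Gamma$-orbit of centers, and we let $E$ be their union. Then
$$M\setminus E=\Gamma\backslash N^\circ,\qquad N^\circ=N\setminus\bigcup_x\{h_x\le4\}.$$
The divisor $E_x$ is the reduced space of $N$ at the level $4$, which is a $\CP^5$-bundle over $F\times F$. Its normal bundle is $\mathcal O(-1)$ divided by $\pm1$, that is, $\mathcal O(-2)$.

\smallskip
\noindent\emph{Monotonicity.} By Proposition \ref{prop:mono}, the class $c_1(M)-[\omega]$ vanishes on $M\setminus E$. By the Thom isomorphism, it is a real linear combination of the classes dual to the $E_x$. Let $C$ be a line in a $\CP^5$ fiber of $E_x$. It has intersection number $-2$ with $E_x$, and does not meet the other divisors. By \eqref{eq:red},
$$\omega(C)=4,\qquad c_1(M)(C)=6-2=4 .$$
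So all the coefficients vanish, and $M$ is monotone.

\smallskip
\noindent\emph{The fundamental group.} The manifold $N$ is simply connected, and $N^\circ$ is homotopy equivalent to the complement in $N$ of a closed submanifold of codimension $12$. So $N^\circ$ is simply connected, and $\pi_1(M\setminus E)=\Gamma$. By van Kampen's theorem, $\pi_1(M)$ is the quotient of $\Gamma$ by the normal closure of the meridians of the divisors. A meridian of $E_x$ is the image of half of a circle orbit. This half orbit joins a point to its image under $\sigma_x$, so the meridian represents the conjugacy class of $\sigma_x$. Since the point reflections generate $\Gamma$, the manifold $M$ is simply connected.

\smallskip
\noindent\emph{The Euler characteristic.} Let $Y$ be the closed manifold $\Gamma_0\backslash(X\times X)$. The group $\Gamma/\Gamma_0$ acts on $Y$ with $s$ fixed points, where $s$ is the number of divisors. The manifold $M\setminus E$ is an $(F\times F)$-bundle over the quotient by this involution of the complement of $s$ balls in $Y$. Since $\chi(F\times F)=16$ and $\chi(E_x)=96$, we get
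$$\chi(M)=16\cdot\frac{\chi(Y)-s}{2}+96s\ \ge\ 8\chi(Y).$$
The Euler form of $X$ is a non-zero constant multiple of the volume form. So the Euler form of $X\times X$ is a positive multiple of the volume form, and $\chi(Y)$ is a fixed positive multiple of the volume of $Y$. The injectivity radius of $Y$ is at least $R/2>j/2$. Hence $\chi(M_j)$ tends to infinity, which proves (1).

\smallskip
\noindent\emph{The tori.} Choose a point $y$ at distance $r_1+r_0+1$ from $o$. The ball $B(y,r_1)$ lies in $B(o,R/4)$. It is disjoint from $B(o,r_0)$ and from its own image under $\sigma_o$. Hence the simply connected open set $\pi^{-1}(B(y,r_1))$ embeds symplectically in $M\setminus E$. It is a translate of $\pi^{-1}(B(o,r_1))$, so it contains the $j$ tori together with the supports of the isotopies between them. The tori are monotone in $M$ by Lemma \ref{lem:gen}. This proves (3), and finishes the proof. \qed

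\section{More examples and remarks}
\subsection{Dimension twelve}
If we do not ask for simple connectivity, displaceable monotone tori already exist in the examples of Reznikov. Take a closed hyperbolic six-manifold $\Gamma\backslash X$ with $\Gamma\subset SO_0(6,1)$. The torus of Proposition \ref{prop:torus} is displaced in $Z$ by a Hamiltonian isotopy with compact support. By residual finiteness and Lemma \ref{lem:inj}, the preimage under $\pi$ of any given ball embeds in some finite cover of $\Gamma\backslash Z$. Taking products with projective spaces, we obtain closed monotone manifolds containing a displaceable monotone torus in every even dimension at least $12$.

\subsection{Floer cohomology with non-unitary line bundle}
All the tori above are displaceable for $j\ge2$. By Hamiltonian invariance \cite[Section 2]{C}, their Floer cohomology vanishes for every flat complex line bundle and every closed complex valued two form which vanishes on the torus. So no choice of the twisting data of \cite{C} extends \cite[Theorem 3.2]{C} to these tori.

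For the tori of Theorem \ref{thm:unir} we can see where the argument of \cite{C} breaks down. It rests on a linear relation, with non-zero coefficients, among the boundaries of the holomorphic discs of Maslov index two. In the toric case these boundaries are the rays of a complete fan \cite{CO}, and such a relation always exists. Now take the product torus in a very large ball, with an almost complex structure which is standard on the ball. A disc of Maslov index two has area $1$, so by the monotonicity formula it cannot leave the ball. The only such discs are therefore the $n$ families of coordinate discs, and their boundaries are linearly independent.

\subsection{Questions}
We do not know whether a simply connected closed monotone manifold must be uniruled. The proof of Lemma \ref{lem:lattice} does not carry over to $Sp(2,1)\times Sp(2,1)$. An involution of $Sp(2,1)$ with the eigenvalues of a point reflection may be the reflection in a quaternionic line, and then the resolution of Section 4 does not apply.

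Our constructions say nothing in dimensions $6$, $8$ and $10$. They also leave open whether a monotone Lagrangian torus in a Fano manifold can be displaceable. Theorem \ref{thm:sc} shows that a proof of non-displaceability in that case has to use more than monotonicity and simple connectivity.

\end{document}
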